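# Degree-independent commuting projections and a quasi-linear solver for simplicial edge elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two theorems about the Lagrange, Nédélec and Raviart–Thomas spaces of degree $p$ on shape-regular triangular and tetrahedral meshes. First, they admit local commuting projections that are bounded in $L^2$ uniformly in $p$. Second, the associated $H^1$, $H(\mathrm{curl})$ and $H(\mathrm{div})$ problems reduce to the lowest-order problem by a preconditioner of quasi-linear cost. Its quality is independent of the mesh size, the degree and the ratio of the two coefficients. Combined with the local multigrid method of Hiptmair and Zheng, it solves the definite Maxwell problem with $N$ unknowns on adaptively refined tetrahedral meshes in $O(N\log^4(p+1)\log(1/\varepsilon))$ arithmetic operations. This is $O(p^3\log^4p)$ per element, where the best previous bound was $O(p^6)$.

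## 1. Introduction

### Setting

Let $n\in\{2,3\}$ and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz polyhedron. Let $\mathcal T$ be a conforming simplicial mesh with shape-regularity constant $\rho$. Let $\Gamma$ be a possibly empty union of closed boundary facets. For $n=3$ we assume that the facets of $\Gamma$ at any vertex form a single fan, so that $\Gamma$ is a surface with boundary.

We use differential forms [1]. For $n=3$ the exterior derivative $d$ on $k$-forms is grad, curl, div for $k=0,1,2$. The space $H\Lambda^k_\Gamma$ is the closure, in the norm $\|u\|+\|du\|$, of the smooth $k$-forms vanishing near $\Gamma$. Here $\|\cdot\|$ is the $L^2$ norm.

Let $V_p^k$ be the conforming space of piecewise $\mathcal P_p^-\Lambda^k$ forms with zero trace on $\Gamma$. Thus $V^1_p$ is the Nédélec space of the first kind and $V_1^k$ is the space of Whitney forms. Elements of the second kind are treated in Section 7.

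We write $h_T=\operatorname{diam}T$, and $\tilde\omega_T$ for the union of the elements meeting $T$. We put $N=p^n\,\#\mathcal T$. **Constants in $\lesssim$ and $\approx$ depend only on $\rho$.**

### Previous results

Hiptmair and Zheng [21] asked how to compute the edge element solution on a locally refined mesh with work proportional to the number of unknowns. They proved that local multigrid achieves this for $p=1$. See [29] for the whole de Rham complex.

For high degree, vertex-patch Schwarz methods converge uniformly in $p$. This is due to Schöberl, Melenk, Pechstein and Zaglmayr [27] for $H^1$ (see [22] for variable degree), and it follows for all $k$ from the bubble transform of Falk and Winther [19]. The patch solves are expensive, however.

On tensor-product cells there are solvers with $O(p^{n+1})$ operations and $O(p^n)$ storage per cell [6]. On tetrahedra the best result I know is that of Brubeck, Farrell, Kirby and Parker [7]. It needs $O(p^6)$ operations and $O(p^4)$ storage, and it covers the stiffness-dominated regime. They point out that no simplicial solver with the tensor-product complexities is known, even for $H^1$. On triangles, Pazner [25] obtains spectrally equivalent low-order systems, which are then passed to algebraic multigrid.

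The second problem concerns $L^2$-bounded commuting projections, the basic tool of finite element exterior calculus [2]. They were constructed by Schöberl and by Christiansen and Winther [9]. Local versions are due to Arnold and Guzmán [3] and to Ern, Guzmán, Potu and Vohralík [16], following [18]. To my knowledge, the constants in all these $L^2$ bounds depend on $p$. The known projections with $p$-explicit bounds need more than $u\in L^2$; see [8, 23].

### New results

**Theorem A.** *For every $p\ge1$ there are projections $\Pi_p:L^2\Lambda^k(\Omega)\to V_p^k$, $0\le k\le n$, such that $d\Pi_pu=\Pi_pdu$ for $u\in H\Lambda^k_\Gamma$, and*
$$\|\Pi_pu\|_T\lesssim\|u\|_{\tilde\omega_T}\qquad(T\in\mathcal T,\ u\in L^2\Lambda^k).$$

In particular, $\|u-\Pi_pu\|_T\lesssim\min_{v\in V_p^k}\|u-v\|_{\tilde\omega_T}$, and the same holds simultaneously for $du$. The uniform boundedness hypothesis behind the improved error estimates and the eigenvalue convergence theory of [2] therefore holds under any combination of mesh refinement and degree elevation.

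For $\tau>0$, let $\mathbf A_p:V_p^k\to(V_p^k)'$ be the operator of
$$a(u,v)=(du,dv)+\tau(u,v).$$

**Theorem B.** *There is an explicit symmetric operator $\mathbf B_{\rm loc}:(V_p^k)'\to V_p^k$ with the following properties.*

1. *It can be set up and applied in $O(N\log^{n+1}(p+1))$ arithmetic operations with $O(N)$ storage. So can $\mathbf A_p$.*
2. *Let $\mathbf B_1$ be any symmetric preconditioner on $V_1^k$ with $\operatorname{spec}(\mathbf B_1\mathbf A_1)\subset[\beta^{-1},\beta]$. Then*
$$\operatorname{spec}\big((\mathbf B_1+\mathbf B_{\rm loc})\mathbf A_p\big)\subset[(C\beta)^{-1},C\beta].$$

*All constants depend only on $\rho$.*

**Corollary C.** *Let $n=3$, $k=1$, $\tau=1$, and let $\mathcal T$ arise from a fixed initial mesh by arbitrary local bisection, under the hypotheses of [21]. Then the Galerkin problem in $V_p^1$ can be solved to relative energy accuracy $\varepsilon\le 1/2$ in $O(N\log^4(p+1)\log(1/\varepsilon))$ operations. The constant is independent of $p$ and of the refinement.*

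*Proof.* By [21, Theorem 4.2], the local multigrid cycle on $V_1^1$ contracts the energy norm uniformly in the number of levels. It costs $O(\#\mathcal T)$. Take its symmetrization as $\mathbf B_1$ and apply conjugate gradients. ∎

The lowest-order solvers of [29] give the analogous corollaries for $H^1$ and $H(\mathrm{div})$.

**Scope.** The degree is the same on all elements and $\tau$ is constant. Operations are counted in exact arithmetic. The preconditioner does not depend on a basis, but the count uses monomials, which are ill-conditioned. Rounding errors are not analysed here.

### Method and credits

Section 2 constructs a Littlewood–Paley decomposition on a simplex that commutes with $d$ and preserves every polynomial space, with boundary conditions. Inserting a projection into a reproducing formula imitates Rychkov's extension operator [26]. The treatment of boundary conditions is related to Muñoz-Sola's liftings [24].

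Section 3 splits the spaces on a patch into such simplex spaces, in the spirit of Ciesielski and Figiel [10]. Shellings were used for $p$-robust estimates by Ern and Vohralík [17].

Section 4 gives a partition of unity that preserves the degree; a related scalar decomposition appears in [13]. Section 5 glues the local operators with Weil's Čech–de Rham argument [5], which also underlies [18]. Section 6 uses an auxiliary space of Hiptmair–Xu type [20].

If an operator $Y$ raises the form degree by $r$, we write $[d,Y]=dY-(-1)^rYd$. Then
$$[d,YZ]=[d,Y]Z+(-1)^rY[d,Z],\qquad [d,[d,Y]]=0.$$

## 2. The reference simplex

Let $\hat T=\{x_i\ge0,\ \sum x_i\le1\}$ and fix $D\subset\{1,\dots,n\}$. Let $X$ be the space of polynomial forms with zero trace on the facets $\{x_i=0\}$, $i\in D$. So $u=\sum_Iu_I\,dx_I$ lies in $X$ exactly when $x_i$ divides $u_I$ for all $i\in D\setminus I$. No condition is imposed on the slanted facet $\Sigma$. We write $\|\cdot\|_1$ for the componentwise $H^1$ norm.

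Let $\iota_i$ be contraction with $e_i$, and put $\kappa=\sum x_i\iota_i$. On $k$-forms,
$$E:=[d,\kappa]=x\cdot\nabla+k.$$
Let $P_q\subset X$ consist of the forms with coefficients of degree at most $q$. The space $X\cap\mathcal P_p^-\Lambda$ is
$$U_p=\{u\in P_p:\ \kappa u\in P_p\}.$$
It contains $P_{p-1}$, and $X=\bigcup_pU_p$. A superscript indicates the form degree.

### 2.1. Accretive operators commuting with $d$

Define the Hardy average $H_if(x)=\int_0^1f(x_1,\dots,sx_i,\dots,x_n)\,ds$, acting on coefficients. By Minkowski's inequality, its $L^2$ norm is at most $\int_0^1s^{-1/2}ds=2$. Put
$$c_i=\begin{cases}(1-H_i)\iota_i,&i\in D,\\ \iota_i,&i\notin D,\end{cases}\qquad c_0=0,\qquad L_i=[d,c_i].$$
For $0\le i\le n$ define
$$\gamma_i=\kappa-c_i,\qquad A_i=3+[d,\gamma_i]=3+E-L_i .$$
Each $A_i$ commutes with $d$, and each $\gamma_i$ is bounded in $L^2$. Since $H_i$ commutes with $\partial_l$ for $l\ne i$, the operator $L_i$ acts componentwise:
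$$(L_iu)_I=\begin{cases}\partial_iu_I,&i\notin D,\\ (1-H_i)\partial_iu_I=\partial_iu_I-u_I/x_i,&i\in D\setminus I,\\ \partial_i(1-H_i)u_I,&i\in D\cap I.\end{cases}\tag{1}$$

**Lemma 1.** *For $0\le i,l\le n$ and $u\in X$:*

(a) *$\gamma_i$ and $A_i$ preserve every $U_p$;*

(b) *$(A_iu,u)\ge\|u\|^2$;*

(c) *$\sum_i\|A_iu\|\approx\|u\|_1$;*

(d) *$(A_i-A_l)A_l=(A_l+1)(A_i-A_l)$.*

*Proof.* (a) The operators $d$ and $\kappa$ preserve $X$ and $U_p$. The operator $c_i$ preserves $X$: the function $(1-H_i)f$ vanishes at $x_i=0$, and divisibility by the other variables is retained. Moreover $c_i$ does not raise the polynomial degree. It anticommutes with $\kappa$, because $H_i$ commutes with $x_l$ for $l\neq i$ and $\iota_i^2=0$. Hence it preserves $U_p$.

(b) On $\Sigma$ the unit normal satisfies $x\cdot\nu=\nu_i=n^{-1/2}$. Put $b=\frac12n^{-1/2}\int_\Sigma|u|^2$. Integration by parts gives
$$(Eu,u)=b+(k-n/2)\|u\|^2 .$$
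So it suffices to show $(L_iu,u)\le b$. Consider a component $f=u_I$ on a segment $0<x_i<\ell$ that ends on $\Sigma$. We need $\int_0^\ell fL_if\le f(\ell)^2/2$. This is immediate in the first two cases of (1). In the third, put $g=H_if$. Then $f=g+x_ig'$ and $f(0)=g(0)$, so
$$\int_0^\ell(f'-g')f=\tfrac12f(\ell)^2-\tfrac12g(\ell)^2-\int_0^\ell x_i(g')^2 .$$

(c) We have $\partial_iH_i=H_i'\partial_i$, where $H_i'$ is the average with weight $s\,ds$. Its norm is at most $2/3$. With (1), this gives $\|A_iu\|\lesssim\|u\|_1$.

Conversely, $\|u\|\le\|A_0u\|$ by (b), and $L_i=A_0-A_i$. In the first and third cases of (1), $\|\partial_iu_I\|\le3\|(L_iu)_I\|$. In the second case we must bound $f/x_i$, where $f=u_I$. Here
$$(A_iu)_I=(x-e_i)\cdot\nabla f+(k+3)f+f/x_i .$$
Multiply by $f/x_i$ and integrate by parts. There are no boundary terms, since $x-e_i$ is tangent to every facet except $\{x_i=0\}$, where $f^2/x_i=0$. As $\operatorname{div}((x-e_i)/x_i)=(n-1)/x_i+1/x_i^2$, we get
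$$\int(A_iu)_I\frac f{x_i}=\frac12\int\frac{f^2}{x_i^2}+\Big(k+3-\frac{n-1}2\Big)\int\frac{f^2}{x_i}.$$
Hence $\|f/x_i\|\le2\|A_iu\|$.

(d) The $L_i$ commute with each other, because they act componentwise in different variables. Each lowers the degree of a monomial by one, so $L_iE=(E+1)L_i$. Finally, $A_i-A_l=L_l-L_i$. ∎

### 2.2. A Littlewood–Paley decomposition

By Lemma 1(b), the Cayley transform of $A_i-1$ is a contraction on each finite-dimensional space $U_p$. Sz.-Nagy's unitary dilation theorem [28] then gives the matrix-valued von Neumann inequality. For every matrix $(g_{ab})$ of rational functions bounded on $\operatorname{Re}z\ge1$,
$$\|(g_{ab}(A_i))\|\le\sup_{\operatorname{Re}z\ge1}\|(g_{ab}(z))\|.\tag{2}$$
Each $g(A_i)$ preserves every $U_p$ and commutes with $d$. Lemma 1(d) gives $(A_i-A_l)g(A_l)=g(A_l+1)(A_i-A_l)$, that is,
$$A_i\,g(A_l)=g^+(A_l)\,A_i+g^\flat(A_l),\tag{3}$$
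where $g^+(z)=g(z+1)$ and $g^\flat(z)=z\big(g(z)-g(z+1)\big)$.

Call a sequence $(g_j)_{j\ge0}$ of rational functions *admissible* if $\sum_j|g_j(z)|^2$ is bounded on $\operatorname{Re}z\ge1$. An *admissible product* is a family $\Xi_{\mathbf j}$, indexed by $\mathbf j=(j_0,\dots,j_n)\in\mathbb N_0^{n+1}$, of products of the factors $g^{(i)}_{j_i}(A_i)$ in a fixed order, with each $g^{(i)}$ admissible. We allow one fixed $\gamma_i$ to be inserted. Applying (2) to a column or a row, one index at a time, gives
$$\sum_{\mathbf j}\|\Xi_{\mathbf j}u\|^2\lesssim\|u\|^2,\qquad\Big\|\sum_{\mathbf j}\Xi_{\mathbf j}v_{\mathbf j}\Big\|^2\lesssim\sum_{\mathbf j}\|v_{\mathbf j}\|^2 .\tag{4}$$
This does not require the $A_i$ to commute.

Suppose $g$ is rational, has no poles in $\operatorname{Re}\zeta\ge0$, and vanishes at $0$ and $\infty$. Then $|g(\zeta)|\lesssim\min(|\zeta|,|\zeta|^{-1})$, so $g_j(z)=g(2^{-j}z)$ is admissible. So is $g_j^+$. So is $g_j^\flat$, because $\tilde g(\zeta)=\zeta g'(\zeta)$ is a function of the same kind and
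$$g_j^\flat(z)=-\int_0^1\frac z{z+s}\,\tilde g\big(2^{-j}(z+s)\big)\,ds .$$

Now let
$$f(\zeta)=\frac{1+5\zeta+10\zeta^2}{(1+\zeta)^5},\qquad\psi(\zeta)=\frac\zeta{(1+\zeta)^3}.$$
Both $1-f$ at $0$ and $f$ at $\infty$ vanish to third order. With $\zeta=2^{-j}z$, put
$$\psi_j(z)=\psi(\zeta),\qquad\varphi_j(z)=\frac{f(\zeta)-f(2\zeta)}{\psi(\zeta)}\quad(j\ge1),\qquad\varphi_0=\frac f\psi,\qquad\eta_j(z)=\frac{\varphi_j(z)}{\zeta}.$$
By the previous paragraph, the sequences $\psi_j$, $\zeta\psi_j$, $\varphi_j$, $\eta_j$ and their $+$ and $\flat$ versions are admissible. (The exceptional terms with $j=0$ are bounded on $\operatorname{Re}z\ge1$.) Also $\sum_j\psi_j\varphi_j=1$, by telescoping.

Define
$$\Phi_{\mathbf j}=\varphi_{j_n}(A_n)\cdots\varphi_{j_0}(A_0),\qquad\Psi_{\mathbf j}=\psi_{j_0}(A_0)\cdots\psi_{j_n}(A_n),\qquad|\mathbf j|=\max_ij_i .$$
All operator series below converge geometrically on each $U_p$. Summing over $j_n$ first, then over $j_{n-1}$, and so on, gives
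$$\sum_{\mathbf j}\Psi_{\mathbf j}\Phi_{\mathbf j}=1.\tag{5}$$

**Lemma 2.** *For $u$ and $v_{\mathbf j}$ in any $U_p$,*
$$\sum_{\mathbf j}4^{|\mathbf j|}\|\Phi_{\mathbf j}u\|^2\lesssim\|u\|_1^2,\qquad\Big\|\sum_{\mathbf j}\Psi_{\mathbf j}v_{\mathbf j}\Big\|_1^2\lesssim\sum_{\mathbf j}4^{|\mathbf j|}\|v_{\mathbf j}\|^2 .$$

*Proof.* Fix $i$. In $2^{j_i}\Phi_{\mathbf j}u$ write $2^{j_i}\varphi_{j_i}(A_i)=\eta_{j_i}(A_i)A_i$, and move this $A_i$ to the right using (3). The result is a sum of at most $n+1$ admissible products, each applied to $u$ or to $A_iu$. The first bound follows from (4) and $4^{|\mathbf j|}\le\sum_i4^{j_i}$.

In $A_i\Psi_{\mathbf j}$, move $A_i$ to the right until it meets $\psi_{j_i}(A_i)$. The result is $2^{j_i}$ times an admissible product, plus at most $n$ admissible products. Apply (4) and Lemma 1(c). ∎

### 2.3. A homotopy and a projection

If $D=\emptyset$, let $m$ be the mean value on $0$-forms. In all other cases let $m=0$.

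**Proposition 3.** *There is an operator $R:X^k\to X^{k-1}$, preserving every $U_p$, with*
$$dR+Rd=1-m,\qquad\|Ru\|_1+\|Rdu\|\lesssim\|u\|.\tag{6}$$
*For each $p$ there is a projection $\pi:X\to U_p$ that commutes with $d$ and satisfies $\|\pi u\|\lesssim\|u\|$.*

For $D=\emptyset$, an operator like $R$ is due to Costabel and McIntosh [11].

*Proof.* Given $\mathbf j$, let $i$ be the first index with $j_i=|\mathbf j|$. Substituting
$$\varphi_{j_i}(A_i)=2^{-|\mathbf j|}\big([d,\gamma_i]+3\big)\eta_{j_i}(A_i)$$
into $\Phi_{\mathbf j}$ gives $\Phi_{\mathbf j}=[d,M_{\mathbf j}]+G_{\mathbf j}$. Here $M_{\mathbf j}$ and $G_{\mathbf j}$ arise from $\Phi_{\mathbf j}$ on replacing that factor by $2^{-|\mathbf j|}\gamma_i\eta_{j_i}(A_i)$ and by $3\cdot2^{-|\mathbf j|}\eta_{j_i}(A_i)$, respectively. By (4), used once for each $i$,
$$\sum_{\mathbf j}4^{|\mathbf j|}\big(\|M_{\mathbf j}u\|^2+\|G_{\mathbf j}u\|^2\big)\lesssim\|u\|^2.\tag{7}$$
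By Lemma 2, the operators
$$R_0=\sum_{\mathbf j}\Psi_{\mathbf j}M_{\mathbf j},\qquad G=\sum_{\mathbf j}\Psi_{\mathbf j}G_{\mathbf j}\tag{8}$$
are bounded from $L^2$ to $H^1$. They preserve every $U_p$, and $G$ commutes with $d$. By (5), $1=[d,R_0]+G$.

To remove $G$, use the Poincaré operator $R_*=\kappa E^{-1}$ on forms of degree $k\ge1$. It preserves every $U_p$. It satisfies $[d,R_*]=1-m_0$, where $m_0$ evaluates $0$-forms at the origin. Since $E^{-1}u=\int_0^1s^{k-1}u(s\,\cdot)\,ds$, Sobolev's inequality gives
$$\|R_*u\|\lesssim\int_0^1s^{k-1-n/6}ds\;\|u\|_{L^6}\lesssim\|u\|_1 .$$
Therefore
$$R=R_0+GR_0+GR_*G\tag{9}$$
is bounded from $L^2$ to $H^1$, and $[d,R]=1-Gm_0G$.

If $D\ne\emptyset$, then $m_0=0$ on $X$. If $D=\emptyset$, then $Gm_0Gu$ is a constant, and we subtract from $Ru$ its mean when $u$ is a $1$-form. In both cases $[d,R]=1-m$. The bound on $Rd=1-m-dR$ follows.

Finally, let $Q_0$ be the $L^2$-orthogonal projection onto $U_p$, and put
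$$Q=\sum_{\mathbf j}\Psi_{\mathbf j}Q_0\Phi_{\mathbf j}.$$
By (5), $Q$ is a projection of $X$ onto $U_p$. By (4) and Lemma 2, it is bounded in both $L^2$ and $H^1$, uniformly in $p$. Set
$$\pi=m+dQR+QRd .$$
This operator commutes with $d$ and maps into $U_p$. By (6), it is the identity on $U_p$ and it is bounded in $L^2$. ∎

## 3. Stars

We identify a mesh simplex $F$ with its set of vertices. Its star $\omega_F$ is the union of the elements containing it, and $h_F=\operatorname{diam}\omega_F$.

Let $X(F)$ be the space of piecewise polynomial forms on $\omega_F$ that have single-valued traces and zero trace on the facets of $\Gamma$ containing $F$. Let $U_p(F)$ be its subspace of piecewise $\mathcal P_p^-\Lambda$ forms. For the empty simplex we put $U_p(\emptyset)=V_p$ and $X(\emptyset)=\bigcup_pV_p$. In this section $F\neq\emptyset$.

**Lemma 4.** *The elements containing $F$ can be ordered as $T_1,\dots,T_M$, with vertex sets $\sigma_i\subset T_i\setminus F$, so that for $F\subset F'\subset T_i$,*
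$$F'\text{ lies in }\Gamma\cup T_1\cup\dots\cup T_{i-1}\iff\sigma_i\not\subset F'.\tag{10}$$

*Proof.* This asks for a shelling of the link of $F$ relative to its part in $\Gamma$. There is nothing to do if the link is empty or zero-dimensional. If it is a cycle or a path, follow it, starting at an end in $\Gamma$ if there is one.

Otherwise the link is a $2$-sphere or a disc, and its part in $\Gamma$ is empty, a boundary arc or the boundary circle. In the first case let $B$ be any triangle. In the other cases attach the cone $B$ over that part. It suffices to grow the disc $B$ one triangle at a time, so that each new triangle meets it in a nonempty union of edges. Then $\sigma_i$ consists of the vertices opposite these edges.

That this is possible is classical [12], and we recall why. A triangle sharing an edge with $B$ fails only if it also meets $B$ in an isolated opposite vertex. One of its other edges then bounds, together with an arc of $\partial B$, a disc outside $B$ that does not contain the triangle. Take such a disc with the fewest triangles. A triangle in it adjacent to the arc cannot fail, since it would give a smaller such disc. ∎

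Identify $T_i$ affinely with $\hat T$, with a vertex of $F$ at the origin. Let $\lambda_w$ denote the hat function of a vertex $w$. The facets $\{\lambda_w=0\}$, $w\in\sigma_i$, become coordinate facets. Let $X_i$ be the space $X$ of Section 2 with these Dirichlet facets.

**Lemma 5.** *There is an isomorphism $\mathcal E:\bigoplus_iX_i\to X(F)$ that commutes with $d$, maps $\bigoplus_iU_p$ onto $U_p(F)$ for every $p$, and satisfies*
$$\|\mathcal E(w_i)\|^2_{\omega_F}\approx\sum_i\|w_i\|^2_{T_i}.$$
*It is a sum of elementwise affine pullbacks.*

*Proof.* Define a continuous, elementwise affine map $\theta_i:\omega_{F\cup\sigma_i}\to T_i$ as follows. It fixes the vertices of $T_i$. It sends the $l$-th remaining vertex to the point of the face $T_i\setminus(F\cup\sigma_i)$ with barycentric coordinates proportional to $(1,l,l^2,\dots)$.

Generalized Vandermonde determinants do not vanish, so $\theta_i$ is injective on each element. In barycentric coordinates only finitely many such maps occur for a given $\rho$. Hence $\theta_i^*$ is bounded in $L^2$.

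For $w\in X_i$, let $\mathcal E_iw$ equal $\theta_i^*w$ on $\omega_{F\cup\sigma_i}$ and zero on the rest of $\omega_F$. A face that does not contain $\sigma_i$ is mapped into a Dirichlet facet of $T_i$, so $\theta_i^*w$ has zero trace there. By (10), $F\cup\sigma_i$ lies neither in $\Gamma$ nor in an earlier element. Therefore $\mathcal E_iw$ belongs to $X(F)$, vanishes on $T_1,\dots,T_{i-1}$, and equals $w$ on $T_i$.

Put $\mathcal E(w_i)=\sum_i\mathcal E_iw_i$. Its inverse is the forward substitution
$$w_i=\Big(u-\sum_{l<i}\mathcal E_lw_l\Big)\Big|_{T_i}.$$
The form in parentheses vanishes on $T_1,\dots,T_{i-1}$, so $w_i\in X_i$ by (10). Since $M\lesssim1$, the inverse is bounded. Affine pullbacks commute with $d$ and preserve $\mathcal P_p^-\Lambda$, which gives the remaining claims. ∎

Transport the operators of Proposition 3 by $\mathcal E$. This gives operators $R,m,\pi$ on each $X(F)$. They satisfy $[d,R]=1-m$, the operator $R$ preserves $U_p(F)$, and $\pi$ is a commuting projection onto $U_p(F)$. On $\omega_F$,
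$$h_F^{-1}\|Ru\|+\|dRu\|+\|Rdu\|+\|mu\|+\|\pi u\|\lesssim\|u\|.\tag{11}$$
By (10), $\sigma_i=\emptyset$ exactly when $i=1$ and $F\not\subset\Gamma$. So $m$ is a projection onto the constant $0$-forms in $X(F)$.

## 4. A partition of unity that preserves the degree

For a vertex $v$ at position $x_v$, consider the vector field
$$\xi_v=\lambda_v\,(x_v-x)=\sum_w\lambda_v\lambda_w(x_v-x_w).$$
With $\mathcal L$ the Lie derivative, define elementwise on $k$-forms
$$\chi_vu=\lambda_vu+\frac1{p+k}\,\mathcal L_{\xi_v}u .$$
Since $\sum_v\xi_v=0$, we have $\sum_v\chi_v=1$.

**Lemma 6.** *If $u\in\mathcal P_p^-\Lambda^k(T)$, then $\chi_vu\in\mathcal P_p^-\Lambda^k(T)$ and*
$$\|\chi_vu\|_T\lesssim\|u\|_T,\qquad\|d\chi_vu\|_T\lesssim\|du\|_T+h_T^{-1}\|u\|_T .\tag{12}$$
*Followed by extension by zero, $\chi_v$ maps $U_p(F\cup\{v\})$ into $U_p(F)$. This includes $F=\emptyset$.*

*Proof.* Let $v\in T$, and put the origin at $v$. Then $\lambda_v=1-\ell$ with $\ell$ linear, and $\xi_v=-\lambda_vx$. Hence
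$$(p+k)\chi_vu=\lambda_v(p+k-E)u-d\lambda_v\wedge w,\qquad w=\kappa u .$$
The operator $E$ multiplies a homogeneous $k$-form of degree $q$ by $q+k$. So both terms have degree at most $p$. Applying $\kappa$ gives
$$\lambda_v(p+k-E)w+\ell w .$$
Here $w$ is a $(k-1)$-form of degree at most $p$. If $w_p$ is its part of degree $p$, the terms of degree $p+1$ are $-\ell w_p+\ell w_p=0$. Thus $\chi_vu\in\mathcal P_p^-\Lambda^k$.

Put $\partial_{vw}=(x_v-x_w)\cdot\nabla$. The Legendre operator $-\sum_{v<w}\partial_{vw}\lambda_v\lambda_w\partial_{vw}$ of $T$ has the eigenvalues $l(l+n)$, $l\le p$, on polynomials $q$ of degree at most $p$ [14]. Therefore
$$\sum_{v<w}\int_T\lambda_v\lambda_w|\partial_{vw}q|^2\le p(p+n)\|q\|_T^2 .$$
As $|\nabla\xi_v|\lesssim1$, this gives $\|\mathcal L_{\xi_v}u\|_T\lesssim p\|u\|_T$, and the same bound holds for $du$. Now (12) follows, because
$$d\chi_vu=d\lambda_v\wedge u+\lambda_vdu+(p+k)^{-1}\mathcal L_{\xi_v}du .$$

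The continuous field $\xi_v$ is tangent to every face. So the trace of $\chi_vu$ on a face is obtained from the trace of $u$ by the same formula. It is zero if the face does not contain $v$. This proves the last assertion. ∎

## 5. Proof of Theorem A

Let $\mathcal C^j$ be the space of alternating families $c=(c_{v_0\dots v_j})$, indexed by the ordered $j$-simplices, with $c_{v_0\dots v_j}\in X(\{v_0,\dots,v_j\})$. Let $\mathcal C^{-1}=X(\emptyset)$. Let $\mathcal C_p^j$ be the subspace with values in the spaces $U_p(F)$.

The Čech differential is
$$(\delta c)_{v_0\dots v_{j}}=\sum_i(-1)^ic_{v_0\dots\widehat{v_i}\dots v_{j}},$$
with restrictions understood. It satisfies $\delta^2=0$ and commutes with $d$. The operators $R,m,\pi$ act componentwise on $\mathcal C^j$ for $j\ge0$. Restrictions of constants are constants, so $m\delta m=\delta m$.

By Lemma 6 we can define $s:\mathcal C_p^j\to\mathcal C_p^{j-1}$ by
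$$(sc)_{v_1\dots v_j}=\sum_v\chi_v\,c_{vv_1\dots v_j},$$
with $s=0$ on $\mathcal C_p^{-1}$. From $\sum_v\chi_v=1$ we get $s\delta+\delta s=1$.

**From global to local forms.** Define $Z_j:X(\emptyset)\to\mathcal C^j$ by
$$Z_0=\delta,\qquad Z_{j+1}=\delta RZ_j .$$
Then $Z_j$ lowers the form degree by $j$, and $\delta Z_j=0$. We claim
$$[d,RZ_j]=(1-m)Z_j,\qquad[d,Z_{j+1}]=-\delta mZ_j .\tag{13}$$
Indeed, $[d,RZ_j]=(1-m)Z_j-R[d,Z_j]$. By induction, starting from $[d,Z_0]=0$, the values of $[d,Z_j]$ are $0$-forms, which $R$ annihilates. This gives the first identity, and applying $\delta$ gives the second.

**From local to global forms.** Define $Y_j:\mathcal C_p^j\to V_p$ by
$$Y_0=s,\qquad Y_{j+1}=(-1)^j[d,Y_j]\,s .$$
Then $Y_j$ raises the form degree by $j$. We claim
$$[d,Y_j]=(-1)^jY_{j+1}\delta.\tag{14}$$
Since $s\delta+\delta s=1$, this follows from $[d,Y_j]\delta=0$. For $j=0$ we have $[d,Y_0]\delta=[d,s\delta]=[d,1]=0$. Inductively, $[d,Y_{j+1}]\delta=[d,Y_{j+1}\delta]=\pm[d,[d,Y_j]]=0$.

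**The projection.** On $X(\emptyset)$ define
$$W=\sum_{j=0}^n(-1)^jY_jmZ_j,\qquad K=\sum_{j=0}^nY_j\pi RZ_j,\qquad\Pi_p=W+dK+Kd .$$
All three take values in $V_p$. By (13) and (14), with $Z_{-1}=0$ and $\mathcal C^{n+1}=0$,
$$[d,W]=\sum_j\big(Y_{j+1}\delta mZ_j-Y_j\delta mZ_{j-1}\big)=0 .$$
Hence $\Pi_p$ commutes with $d$.

On $V_p$ the factor $\pi$ in $K$ can be dropped. Then (13) and (14) give
$$[d,K]=\sum_j(-1)^j\big(Y_{j+1}Z_{j+1}+Y_jZ_j-Y_jmZ_j\big)=Y_0Z_0-W=1-W .$$
Thus $\Pi_p$ is a projection onto $V_p$, and
$$u=Wu+dKu+Kdu\qquad(u\in V_p).\tag{15}$$

**Bounds.** Fix $T$, write $h=h_T$, and let $\|u\|_*=\|u\|_T+h\|du\|_T$. In this norm $\chi_v$ is bounded by (12), and $d$ has norm at most $h^{-1}$. So $Y_j$, which acts elementwise, has norm $\lesssim h^{-j}$.

Only components indexed by faces of $T$ contribute on $T$. These components of $Z_ju$ depend only on $u|_{\tilde\omega_T}$. By (11), $Z_j$ has $L^2$ norm $\lesssim h^j$. Also by (11), $\pi R$ maps $L^2$ to $\|\cdot\|_*$ with norm $\lesssim h$. These facts bound $W$, $K$ and $dK$.

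It remains to bound $Kd$. For $j\ge1$, the operator $Z_jd=(\delta R)^{j-1}\delta(Rd)\delta$ has $L^2$ norm $\lesssim h^{j-1}$. The term with $j=0$ is $s\pi(Rd)\delta$, a product of $L^2$-bounded operators. Altogether,
$$\|Wu\|_T+h_T^{-1}\|Ku\|_T+\|dKu\|_T+\|Kdu\|_T\lesssim\|u\|_{\tilde\omega_T}.\tag{16}$$

**Density.** A smooth form vanishing near $\Gamma$ is a finite sum of terms $g\,d\lambda_{v_1}\wedge\dots\wedge d\lambda_{v_k}$, with $g$ smooth and vanishing near $\Gamma$. The elementwise Bernstein polynomials of $g$ are continuous, vanish on $\Gamma$, and converge to $g$ in $C^1$ on each element. So $X(\emptyset)$ is dense in $L^2\Lambda^k$ and in $H\Lambda^k_\Gamma$. Extending $\Pi_p$ by continuity proves Theorem A. ∎

The solver needs one more property of $W$.

**Lemma 7.** *$W$ takes values in $V_1$.*

*Proof.* On $k$-forms, $Wu=Y_kc$ for an alternating family $c$ of constants. On an element, $Y_kc$ is a sum over ordered tuples of distinct vertices. Each term is $c_{v_0\dots v_k}$ times a fixed combination of words applied to the function $1$. Every word contains each of $\chi_{v_0},\dots,\chi_{v_k}$ once, and contains $d$ exactly $k$ times.

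For $w\ne v$ we have $\mathcal L_{\xi_v}\lambda_w=-\lambda_v\lambda_w$. Also $\mathcal L_{\xi_v}$ is a derivation commuting with $d$. So each word yields a universal combination of products that contain exactly one of $\lambda_{v_i}$, $d\lambda_{v_i}$ for each $i$. In a $k$-form of this type exactly one factor is undifferentiated. Its antisymmetrization in $v_0,\dots,v_k$ is a multiple of the Whitney form. ∎

## 6. Proof of Theorem B

We use Nepomnyaschikh's fictitious space lemma [15, 20]. Let $\mathcal J$ map a Hilbert space with Gram operator $\mathbf M$ into a Hilbert space with Gram operator $\mathbf A$. If $\|\mathcal J\|\le c_1$ and $\mathcal J$ has a right inverse of norm at most $c_0$, then
$$\operatorname{spec}(\mathcal J\mathbf M^{-1}\mathcal J^T\mathbf A)\subset[c_0^{-2},c_1^2].$$

### 6.1. A solver on the reference simplex

For $\mu\ge1$ let $\|u\|_{(\mu)}^2=\|du\|^2+\mu^2\|u\|^2$.

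**Proposition 8.** *For every $D$, $p$ and $\mu\ge1$, the Gram operator of $\|\cdot\|_{(\mu)}$ on $U_p^k$ has a preconditioner with absolute spectral bounds that costs $O(p^n\log^{n+1}(p+1))$ operations.*

*Proof.* **Construction.** Let $S=S_0\cdots S_n$ with $S_i=\mu(\mu+A_i)^{-1}$. It commutes with $d$ and is bounded in $L^2$. Using (2) and (3) as in Lemma 2, we get $\|Su\|_1\lesssim\mu\|u\|$. The identity
$$1-S=\mu^{-1}\sum_iS_0\cdots S_iA_i$$
gives $\|(1-S)u\|\lesssim\mu^{-1}\|u\|_1$. Thus
$$\|Su\|_{(\mu)}\lesssim\mu\|u\|,\qquad\|(1-S)u\|_{(\mu)}\lesssim\|u\|_1.\tag{17}$$

Give $P_{p-1}^{k+1}\times P_p^k\times P_{p-1}^k$ the squared norm $\|g_1\|^2+\mu^2\|g_2\|^2+\mu^2\|g_3\|^2$. Define
$$\mathcal J(g_1,g_2,g_3)=(1-S)Rg_1+SRdg_2+(dR+m)g_3\in U_p^k .$$
This map is bounded, by (6) and (17). A bounded right inverse is
$$u\mapsto(du,\ u,\ u-Rdu).$$
Indeed, $u-Rdu=(dR+m)u$ is closed, lies in $P_{p-1}$, and is fixed by $dR+m$. Only $L^2$ Gram matrices remain to be inverted.

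**Truncation.** Restrict the sums (8) to $|\mathbf j|\le J$, and let $R'$ be the operator that results in place of $R$. It still preserves $U_p$. Markov's inequality $\|u\|_1\lesssim p^2\|u\|$ and (2) give $\|\eta_j(A_i)\|\lesssim2^{-j}p^2$ on $U_p$. So the part of (7) with $|\mathbf j|>J$ is $\lesssim4^{-J}p^4\|u\|^2$. Hence
$$\|(R-R')u\|_1\lesssim2^{-J}p^2\|u\|\qquad(u\in U_p).$$
By (17) and Markov's inequality for $dg_2$, replacing $R$ by $R'$ changes $\mathcal J$ by $O(2^{-J}p^4)$ in norm. Take $J=\lceil4\log_2p\rceil+J_0$ with $J_0$ a large absolute constant. By a Neumann series, the truncated map $\mathcal J'$ still has a bounded right inverse. The preconditioner is $\mathcal J'\mathbf M^{-1}\mathcal J'^T$.

**Cost of $\mathcal J'$.** Use monomial coordinates. The operators $d$, $\kappa$, $c_i$ and $E^{-1}$ are sparse. By (1), $A_i$ is triangular with at most two entries per column. So each resolvent, and each factor $\psi_j(A_i)$, $\varphi_j(A_i)$, $\eta_j(A_i)$, costs $O(p^n)$. The truncated sums have $(J+1)^{n+1}$ terms, which can be accumulated one at a time. The same count applies to $\mathcal J'^T$.

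**Cost of $\mathbf M^{-1}$.** Each component of $P_q^k$ consists of the polynomials of some degree at most $p$, multiplied by a fixed $x^\epsilon$ with $\epsilon\in\{0,1\}^n$. The inverse Gram matrix is $\mathbf C\mathbf D\mathbf C^T$. Here $\mathbf C$ converts an orthogonal basis for the weight $x^{2\epsilon}$ to monomials, and $\mathbf D$ is an explicit diagonal matrix.

Put $y=1-x_1$ and $x'=(x_2,\dots,x_n)$. The standard orthogonal basis [14] consists of the products
$$q(y)\,y^b\phi(x'/y).$$
Here $\phi$ is a basis polynomial of degree $b$ in $n-1$ variables, and $q$ is a Jacobi polynomial whose parameters depend on $b$ and $\epsilon$. To apply $\mathbf C$:

1. For each $\phi$, expand the Jacobi sum in powers of $y$.
2. For each power of $y$, convert the sum over $\phi$ recursively.
3. Substitute $y=1-x_1$.

A univariate orthogonal expansion of degree $p$ is converted to monomials in $O(p\log^2(p+1))$ operations, and the transposed map has the same cost [4]. A Taylor shift is a convolution after factorial scaling, so the FFT computes it in $O(p\log(p+1))$ operations. Hence $\mathbf M^{-1}$ costs $O(p^n\log^2(p+1))$. ∎

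### 6.2. The global preconditioner

Consider the space
$$V_1^k\times\prod_vU_p^k(v)\times\prod_vU_p^{k-1}(v),$$
where the last factor is absent for $k=0$. Give $(u_1,(y_v),(z_v))$ the squared norm
$$a(u_1,u_1)+\sum_v\Big(\|dy_v\|^2+(\tau+h_v^{-2})\|y_v\|^2\Big)+\tau\sum_v\Big(\|dz_v\|^2+h_v^{-2}\|z_v\|^2\Big).\tag{18}$$
Map it to
$$u_1+\sum_v\chi_vy_v+d\sum_v\chi_vz_v\in V_p^k .\tag{19}$$
By (12) and the finite overlap of the stars, this map is bounded into the energy norm.

To construct a right inverse, split $u=u'+u''$ with
$$u'=\sum_{\tau h_v^2>1}\chi_vu .$$
By (12), $a(u',u')\lesssim a(u,u)$, and so $a(u'',u'')\lesssim a(u,u)$. Put
$$u_1=Wu'',\qquad z_v=Ku''|_{\omega_v},\qquad y_v=\big(Kdu''+1_{\{\tau h_v^2>1\}}\,u\big)\big|_{\omega_v}.$$
Lemma 7 shows that $u_1\in V_1^k$. By (15) and $\sum_v\chi_v=1$, the image of this element under (19) is $u$.

The form $u''$ is supported in stars with $\tau h_v^2\le1$. By locality, $\tau\lesssim h_T^{-2}$ on every element where $Kdu''\ne0$. Now (16) and $dW=Wd$ show that (18) is $\lesssim a(u,u)$.

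By Lemma 5 and scaling, the term for $y_v$ in (18) is equivalent to
$$h_v^{n-2k-2}\sum_i\|w_i\|_{(\mu)}^2,\qquad\mu^2=1+\tau h_v^2 ,$$
where the $w_i$ are the components of $\mathcal E^{-1}y_v$ on $\hat T$. The term for $z_v$ has the same form, with $\mu=1$ and prefactor $\tau h_v^{n-2k}$.

Precondition these blocks by Proposition 8 and the first block by $\mathbf B_1$. The fictitious space lemma gives a preconditioner $\mathbf B_1+\mathbf B_{\rm loc}$ with the asserted spectrum.

**Cost.** Store forms by their elementwise monomial coefficients, and functionals by unassembled elementwise moments. Conjugate gradients needs nothing more, because the preconditioner depends only on the restriction of a functional to $V_p^k$.

There are at most $2(n+1)\#\mathcal T$ reference solves. Each $\chi_v$ is sparse. An affine pullback factors into a bounded number of permutations, scalings, shifts and shears. Each shift or shear amounts to $O(p^{n-1})$ univariate Taylor shifts, so it costs $O(p^n\log(p+1))$.

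The Gram matrix $(\int_{\hat T}x^{\alpha+\alpha'})$ depends only on $\alpha+\alpha'$. Hence $\mathbf A_p$ is applied by FFT at the same cost per element. The set-up consists of the shellings and $O(p^n)$ explicit constants. This proves Theorem B. ∎

## 7. Elements of the second kind

Let $\hat V_p^k$, $p\ge1$, be the conforming space of piecewise $\mathcal P_p\Lambda^k$ forms with zero trace on $\Gamma$. Then
$$V_p\subset\hat V_p\subset V_{p+1},\qquad d\hat V_p\subset V_p,\qquad dV_{p+1}\subset\hat V_p .$$
In a standard finite element complex [1], the $k$-th space is either $V^k_{p_k}$ with $p_k=p_{k-1}$, or $\hat V^k_{p_k}$ with $p_k=p_{k-1}-1$. Both theorems extend to all these complexes, with $\tilde\omega_T$ enlarged by a bounded number of layers. We write $K_q,W_q$ for the operators of Section 5 at degree $q$.

**Projections.** For the at most $n+1$ degrees that occur, replace $\Pi_q$ by $\Pi_q\Pi_{q+1}\cdots\Pi_{p_0}$. Then $\Pi_q\Pi_{q+1}=\Pi_q$. Put
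$$\hat\Pi_q=\Pi_q+(1-\Pi_q)\,dK_{q+1}(\Pi_{q+1}-\Pi_q).$$
This operator is locally $L^2$-bounded, maps into $\hat V_q$, and satisfies $d\hat\Pi_q=\Pi_qd$.

For closed $z\in V_{q+1}$, identity (15) and Lemma 7 give $(1-\Pi_q)dK_{q+1}z=(1-\Pi_q)z$. The form $z=(\Pi_{q+1}-\Pi_q)u$ is closed when $u\in\hat V_q$, and also when $u$ is closed. In both cases $\hat\Pi_qu=\Pi_{q+1}u$. So $\hat\Pi_q$ is a projection onto $\hat V_q$, and $\hat\Pi_qd=d\Pi_{q+1}$. These are the required commutation relations.

**Solver.** For $\hat V_p^k$, take the $z_v$ in (18) and (19), and their $\chi_v$, of degree $p+1$. Write $u=\Pi_pu+z$, where $z\in V_{p+1}$ is closed. By Theorem A this splitting is stable in the energy norm. Decompose $\Pi_pu$ as in Section 6.2. Decompose $z=W_{p+1}z+dK_{p+1}z$, which is stable by (16). The rest of the proof is unchanged.
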